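# Almost every locally Hamiltonian flow has minimal self-joinings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every smooth area-preserving flow with non-degenerate fixed points, on a surface of any genus, has minimal self-joinings on each minimal component. In particular it is prime and mildly mixing there. We also prove that any two of its rescalings with different absolute speeds are disjoint. Symmetric and asymmetric logarithmic singularities are treated by one argument.

## 1. Introduction

An ergodic flow $(\varphi_t)$ on $(X,\mu)$ has *minimal self-joinings* (MSJ) if its only ergodic self-joinings are $\mu\otimes\mu$ and the *off-diagonal* measures $(\mathrm{id},\varphi_t)_*\mu$. Two flows are *disjoint* if their only joining is the product measure.

Let $S$ be a closed connected oriented surface with a smooth area form. A smooth closed 1-form defines an area-preserving, or *locally Hamiltonian*, flow. If the form is Morse, $S$ splits into finitely many periodic and minimal components.

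**Theorem A.** Let $Z\subset S$ be finite and nonempty. There is a set of full Lebesgue measure in $H^1(S,Z;\mathbb R)$ with the following property. Take any smooth closed Morse 1-form with zero set $Z$ and class in this set, and let $(\varphi_t)$ be the restriction of its flow to a minimal component. Then:

1. $(\varphi_t)$ has minimal self-joinings.
2. $(\varphi_{\kappa t})$ and $(\varphi_{\kappa' t})$ are disjoint for all nonzero real $\kappa,\kappa'$ with $|\kappa|\ne|\kappa'|$.

We deduce this from a theorem on special flows. Let $T$ be an exchange of $d\ge2$ intervals of $I=[0,1)$. Let $B$ be the set of its $d-1$ interior partition points, and put $\|x\|=\operatorname{dist}(x,B)$. Let $\mathrm{Log}(T)$ be the class of $f\in C^2([0,1]\setminus B)$ with $\inf f>0$ such that
$$\lim_{x\to\beta^\pm}(x-\beta)^2f''(x)=C_\beta^\pm(f)\in(0,\infty)\qquad(\beta\in B).$$
No relation between these constants is assumed. Write $T^f$ for the special flow over $T$ under $f$.

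**Theorem B.** For every irreducible permutation and almost every length vector, the following hold for all $f,g\in\mathrm{Log}(T)$.

1. $T^f$ has minimal self-joinings.
2. If $\int f\ne\int g$, then $(T^f_t)$ is disjoint from both $(T^g_t)$ and $(T^g_{-t})$.

**Corollary C.** The flows in Theorems A and B have no nontrivial proper factors, commute only with their own time maps, and are mildly mixing. They have minimal self-joinings of all orders.

### Previous results and what is new

There are two typical cases. Without saddle loops, the singularities are symmetric. The flow is then weakly mixing and not mixing (Ulcigrai [U1, U2]), and has singular spectrum (Frączek–Kanigowski–Ulcigrai [FKU]). With saddle loops, the minimal components are typically mixing (Ravotti [Rav]). They satisfy a switchable Ratner property, so non-product ergodic joinings have finite fibres (Fayad–Kanigowski [FK], Kanigowski–Kułaga-Przymus–Ulcigrai [KKU]).

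* **Self-joinings.** Frączek and Lemańczyk [FL2] proved MSJ for certain von Neumann flows over bounded type rotations. Zhai [Z] proved it for typical Arnol'd flows, in genus one with one asymmetric singularity. He raises the symmetric and higher genus cases as open, noting that cancellations might produce nontrivial joinings. Theorems A(1) and B(1) settle both cases.
* **Mild mixing.** In the symmetric case this was known for bounded type interval exchanges, a set of measure zero (Kanigowski–Kułaga-Przymus [KK]). Corollary C gives it almost everywhere.
* **Rescalings.** Disjointness of rescalings was known for Arnol'd flows in genus one (Kanigowski–Lemańczyk–Ulcigrai [KLU]), and for rational speeds in the symmetric case (Berk–Ulcigrai [BU]). The asymmetric higher genus case is stated as open in [BU]. Theorem A(2) settles it and removes the rationality restriction.

Degenerate saddles are not treated here.

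### Method

We start from Kanigowski's treatment [K] of Ratner's drift argument [R] for roofs with infinitely many jumps, which builds on [FL1]. There one isolates finitely many large jumps of the drift between nearby orbits and bounds the tail uniformly. A separate estimate on level sets of Birkhoff sums excludes partial rigidity.

In our setting the rescaled drift also has infinitely many jumps, one of size about $1/|v|$ for each passage at rescaled distance $|v|$ from a saddle. Their sum diverges logarithmically. However, the tail is small on windows of length $o(N/\log N)$ inside an orbit of length $N$, and the ergodic theorem holds on all these windows at most scales $N$ (Lemma 4).

Comparing two nearby pairs of orbits, as in [KLU], we find that a non-product joining makes the large jumps in its two coordinates match. The jumps determine a point of the renormalized translation surface (Lemma 3), so each coordinate shadows a time shift of the other. A level set estimate (Lemma 5) prevents this shift from tending to infinity.

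## 2. Preliminaries

Write $f^{(k)}$, $k\in\mathbb Z$, for the Birkhoff cocycle. On $X^f=\{(x,s):0\le s<f(x)\}$ we have
$$T^f_t(x,s)=(T^kx,\ s+t-f^{(k)}(x)),\qquad f^{(k)}(x)\le s+t<f^{(k+1)}(x).$$
We ignore the countably many orbits that meet $B$. For $f\in\mathrm{Log}(T)$, integration gives
$$(x-\beta)f'(x)\to-C^\pm_\beta(f)\quad(x\to\beta^\pm),\qquad |f'(x)|\le \frac C{\|x\|},\qquad f(x)\le C\log\frac2{\|x\|}.\tag{1}$$

We often use the following *non-splitting* fact. If $x,x+a\in I$, $|a|$ is small, and $\|T^ix\|>|a|$ for $|i|\le k+1$, then $T^i(x+a)=T^ix+a$ for $|i|\le k$. For forward iterates this is immediate. For backward iterates, note also that by irreducibility a point within $|a|$ of $0$ or $1$ has its preimage within $|a|$ of $B$.

### Generic surfaces

A translation surface $Y$ comes with a finite nonempty set $\Sigma$ of singularities, which may include marked points. Let $\Gamma(Y)\subset\mathbb R$ be the group of vertical periods of $H_1(Y,\Sigma;\mathbb Z)$. Let $\mathcal G$ be the set of area-one surfaces such that:

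* the horizontal and the vertical period maps are each injective on $H_1(Y,\Sigma;\mathbb Z)$;
* $\kappa\Gamma(Y)=\Gamma(Y)$ only for $\kappa=\pm1$.

Given the first condition, the second fails only when the vector of vertical periods is an eigenvector of a matrix in $GL_d(\mathbb Z)\setminus\{\pm\mathrm{Id}\}$. So $\mathcal G$ has full measure in each stratum. It is invariant under the Teichmüller flow $\operatorname{diag}(2^t,2^{-t})$. Its surfaces have no horizontal or vertical saddle connections. Hence every infinite vertical ray on them is dense.

Veech's zippered rectangle construction suspends $T$ to an area-one surface $M$. The interval $I$ is horizontal, and $T$ is the first return map of the vertical flow. The return time $h$ is a positive step function with $\int h=1$. The upward segments from the points of $B$ to $\Sigma$ lie one on each incoming vertical separatrix. Put $M_n=\operatorname{diag}(2^n,2^{-n})M$.

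Call $T$ *admissible* if it is minimal and uniquely ergodic, and there are a suspension $M$ and a compact set $\mathcal K\subset\mathcal G$ such that $\{n:M_n\in\mathcal K\}$ has lower density greater than $0.99$.

**Lemma 1.** Almost every $T$ is admissible.

*Proof.* Almost every $T$ is minimal and uniquely ergodic, and the Teichmüller flow on each stratum component is ergodic for a finite measure in the Lebesgue class [M, V]. Choose a compact $\mathcal K_0\subset\mathcal G$ of normalized measure greater than $0.99$. The orbits that spend a proportion greater than $0.99$ of their time in $\mathcal K_0$ form an invariant set of full measure. By Fubini's theorem in the length and suspension coordinates, almost every $T$ has a suspension in this set. Let $\mathcal K$ be the union of the images of $\mathcal K_0$ under the flow for $|t|\le1$. ∎

From now on $T$ is admissible.

**Lemma 2.** There is $c_0\in(0,1)$ such that, whenever $M_n\in\mathcal K$,
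$$|T^kx-x|\ge c_02^{-n}\qquad(1\le k\le c_02^n).\tag{2}$$
Moreover, let $J$ be a block of at most $R2^n$ consecutive integers. Then each interval of length $2^{-n}$ contains $O_R(1)$ of the points $T^kx$, $k\in J$, and for every $w>0$,
$$\sum_{k\in J,\ \|T^kx\|\ge w}\frac1{\|T^kx\|}\le C_R\Big(\frac1w+n2^n\Big).\tag{3}$$

*Proof.* If (2) fails, close up the vertical segment from $x$ to $T^kx$ along $I$. On $M_n$ this curve has nonzero holonomy and length at most $c_0(1+\max h)$. For small $c_0$ this is impossible on $\mathcal K$.

The counting bound follows by cutting $J$ into $O_R(1)$ blocks to which (2) applies. For (3), group the terms according to the intervals $w+[i,i+1)2^{-n}$, $0\le i\le2^n$, containing $\|T^kx\|$. ∎

## 3. Crossings determine the point

Let $x\in Y$ be a point whose vertical line $(x(\tau))_{\tau\in\mathbb R}$ avoids $\Sigma$. A *crossing* of $x$ is a pair $(\tau,v)$ such that $x(\tau)$ lies on a horizontal separatrix, at signed horizontal displacement $v$ from its singularity. If $Y\in\mathcal G$, there is at most one crossing at each time $\tau$.

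Two crossings $(\tau_1,v_1)$ and $(\tau_2,v_2)$ define a horizontal–vertical–horizontal path between singularities. Its class in $H_1(Y,\Sigma;\mathbb Z)$ has holonomy $(v_1-v_2,\tau_2-\tau_1)$.

**Lemma 3.** Let $Y\in\mathcal G$ and $\kappa\neq0$, and let $x,y\in Y$ have vertical lines avoiding $\Sigma$. Suppose that, for every $\tau>0$, $x$ has a crossing $(\tau,v)$ if and only if $y$ has a crossing $(\kappa\tau,v')$. Suppose also that $|v'/v|$ is bounded. Then $|\kappa|=1$. If $\kappa=1$, then $x=y$.

*Proof.* For $o\notin\Sigma$, let $V(o)$ be the set of holonomy vectors of the shortest segments from $o$ to $\Sigma$. They lie on the boundary of an immersed open disc centred at $o$ and free of singularities. We use the Delaunay decomposition [MS, §4]: the convex hulls of the sets $V(o)$ with $\#V(o)\ge3$ map to the faces $\Delta(o)$ of a cell decomposition of $Y$ with vertex set $\Sigma$. Distinct centres give distinct faces.

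Suppose $|\tau_j|\to\infty$ and $x(\tau_j)\to o$. A crossing $(\tau,v)$ gives a path from $x(\tau_j)$ to $\Sigma$, first vertical and then horizontal, with holonomy $(-v,\tau-\tau_j)$. We observe:

$(*)$ The shortest limit points of these vectors, as $j\to\infty$, are exactly the elements of $V(o)$. If two crossings have vectors tending to $w,w'\in V(o)$, then for large $j$ their class is that of the chord $[w,w']$.

Indeed, consider a vertical–horizontal path from the centre of the disc to a point of the closed disc. Except possibly for its endpoint, it stays in the open disc. So it can end in $\Sigma$ only at an element of $V(o)$. Conversely, each element of $V(o)$ produces a crossing of every nearby nonsingular vertical line. The statement about classes follows by homotopy in the disc. If instead $o\in\Sigma$, then $0$ is a limit point.

Vertical rays are dense, so by $(*)$ every Delaunay edge is the class of two crossings on any given half of the line. These edges generate $H_1(Y,\Sigma;\mathbb Z)$. Thus the differences of crossing times on a half-line generate $\Gamma(Y)$. Hence $\kappa\Gamma(Y)=\Gamma(Y)$, and $|\kappa|=1$.

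Let $\kappa=1$. Corresponding pairs of crossings of $x$ and $y$ have the same vertical period, so they have the same class. Therefore $v-v'$ is constant. By density there are crossings with $v\to0$, and for these $v'\to0$. So $v=v'$ always.

Choose a Delaunay centre $o$ and times $\tau_j\to+\infty$ with $x(\tau_j)\to o$ and $y(\tau_j)\to o'$. By $(*)$, $V(o')=V(o)$. Moreover, the counterclockwise sides $e_1,\dots,e_r$ of $\Delta=\Delta(o)$ are homologous to the corresponding sides $e'_1,\dots,e'_r$ of $\Delta'=\Delta(o')$. Here $r\ge3$.

Suppose $\Delta\ne\Delta'$. Then $e_i\ne e_i'$, since their left faces differ, and $e_i\ne-e_i'$, since their holonomies agree. Write $e_i-e'_i=\partial c_i$, where $c_i$ is an integer function on faces. In passing from right to left, $c_i$ increases by $1$ across $e_i$ and decreases by $1$ across $e_i'$. It is unchanged across other edges.

The edge $e_i$ has nonzero holonomy, so it is not a boundary. Hence its dual edge does not disconnect the dual graph. Take a simple dual path from $\Delta$ to the right face of $e_i$ that avoids $e_i$. Along it $c_i$ drops by $1$, so it must cross $e_i'$ into $\Delta'$. Thus $c_i(\Delta)-c_i(\Delta')=1$.

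The chain $\sum_ic_i-\Delta+\Delta'$ has zero boundary, so it is constant. But its values at $\Delta$ and $\Delta'$ differ by $r-2\neq0$, a contradiction.

Hence $o=o'$. Equality of the crossing vectors now gives $x(\tau_j)=y(\tau_j)$ for large $j$, and so $x=y$. ∎

We need two further facts about crossings.

**Visits are crossings.** Fix $V>0$ and let $N=2^n$ be large. The crossings of $x\in I$ on $M_n$ with $|v|\le V$ correspond bijectively to the indices $k$ with $\|T^kx\|\le V/N$, through
$$T^kx=\beta+v/N,\qquad \tau=\big(h^{(k)}(x)+O(1)\big)/N.\tag{4}$$
The horizontal separatrix determines $\beta$ and the sign of $v$. To see this, use thin rectangles along the vertical segments from $B$ to $\Sigma$.

**Crossings converge.** Suppose pointed surfaces $(Y_j,x_j)$ converge to $(Y,x)$ in a stratum, where $Y\in\mathcal G$ and the vertical line of $x$ avoids $\Sigma$. We identify $Y_j$ with $Y$ by piecewise affine maps whose derivatives tend to the identity. Then each crossing of $x$ is the limit of an eventually unique sequence of crossings of $x_j$, and every finite limit of crossings of $x_j$ is a crossing of $x$. Indeed, $Y$ has no horizontal saddle connections, so bounded pieces of horizontal separatrices converge, and their intersections with the vertical line are transverse.

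## 4. The ergodic theorem on logarithmically short windows

For a large integer $P$, write $\operatorname{Av}=P^{-1}\sum_{\sqrt P<n\le P}$.

**Lemma 4.** Let $z\mapsto z_t$ be an ergodic probability-preserving flow, and let $\chi\in L^2$ have mean zero. Fix $q\in\mathbb N$. Put $p=\lceil\log_2P\rceil+q$ and
$$W_n(z)=\max_{0\le i<q2^p}\Big|2^{p-n}\int_{i2^{n-p}}^{(i+1)2^{n-p}}\chi(z_t)\,dt\Big|.$$
Then $\operatorname{Av}\|W_n\|_2\to0$ as $P\to\infty$.

*Proof.* Let $\chi_n(z)=2^{-n}\int_0^{2^n}\chi(z_t)\,dt$ and $e_n=\|\chi_{n+1}-\chi_n\|_2^2$. The function $m(\xi)=(e^{i\xi}-1)/(i\xi)$ satisfies $|m(2\xi)-m(\xi)|\le C\min(|\xi|,|\xi|^{-1})$. The spectral theorem therefore gives the classical square function bound $\sum e_n<\infty$ (cf. [JKRW]).

The average over a dyadic interval of length $2^{n-j}$ differs from the average over its parent by a time translate of $\pm(\chi_{n-j}-\chi_{n-j+1})$. Bounding each maximum by an $\ell^2$ sum, we get
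$$\|W_n\|_2\le\sqrt q\,\|\chi_n\|_2+\sum_{j=1}^p(q2^je_{n-j})^{1/2}.$$
The first term tends to $0$ by the mean ergodic theorem. By Cauchy–Schwarz, the average of the second is at most
$$C\sqrt q\,2^{p/2}P^{-1/2}\Big(\sum_{i>\sqrt P-p}e_i\Big)^{1/2}.$$
This tends to $0$ because $2^p\le2^{q+1}P$. ∎

## 5. Non-product joinings

Fix $f,g\in\mathrm{Log}(T)$ and $\iota\in\{1,-1\}$. Let $\rho$ be an ergodic joining of $(T^f_t)$ and $(T^g_{\iota t})$ other than the product. We consider two cases:

* **Case I:** $\int f\ne\int g$. We will reach a contradiction.
* **Case II:** $f=g$ and $\iota=1$. We will show that $\rho$ is off-diagonal.

By ergodic decomposition, these two statements prove Theorem B. Write $z=(x,s,y,u)\in X^f\times X^g$, and let $z_t$ be its image under the product flow.

The set of $v$ with $(\mathrm{id}\times T^g_v)_*\rho=\rho$ is a closed subgroup of $\mathbb R$. It is proper, since $T^g$ is ergodic and $\rho$ is not the product. So it is discrete.

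Choose a compact set $K$ of $\rho$-generic points with $\rho(K)>0.9$, contained in
$$\{x,y\notin B,\ 0<s<f(x),\ 0<u<g(y)\}.$$
Choose $\zeta>0$ so that the subgroup meets $[-\zeta,\zeta]$ only in $0$, and so that the heights $s,u$ on $K$ stay at least $2\zeta$ from floor and roof. Choose $U$ with $s+u\le U$ on $K$. Put
$$K'=\{(x,y,u-\iota s):(x,s,y,u)\in K\}.$$

If $z$ is generic for $\rho$, then $(\mathrm{id}\times T^g_v)z_t$ is generic for $(\mathrm{id}\times T^g_v)_*\rho$, because $T^g_v$ is continuous almost everywhere. Hence $K'$ contains no two points $(x,y,v)$, $(x,y,v')$ with $0<|v-v'|\le\zeta$. By compactness there is a function $\omega$, with $\omega(r)\to0$ as $r\to0$, such that for $(x,y,v),(x',y',v')\in K'$,
$$|x-x'|,|y-y'|\le r\ \text{ and }\ |v-v'|\le\zeta\quad\Longrightarrow\quad|v-v'|\le\omega(r).\tag{5}$$

### Long time shifts do not concentrate near $K$

Using the maximum norm, define
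$$E(\Theta,\varepsilon)=\Big\{\xi\in I:\ \operatorname{dist}\big((\xi,T^j\xi,\Theta-f^{(j)}(\xi)),K'\big)\le\varepsilon\text{ for some }j\in\mathbb Z\Big\}.$$

**Lemma 5.** $\displaystyle\lim_{\varepsilon\to0}\limsup_{|\Theta|\to\infty}\operatorname{Leb}E(\Theta,\varepsilon)=0$.

*Proof.* Let $F=f^{(j)}$ with $|j|$ large, and let $J$ be a maximal interval on which $F$ is continuous. We claim that for small $\varepsilon$ and all $\gamma\in\mathbb R$,
$$\operatorname{Leb}\{\xi\in J:|F-\gamma|\le\varepsilon\}\le C\sqrt\varepsilon\ \operatorname{Leb}\{\xi\in J:|F-\gamma|\le1\},\tag{6}$$
with $C$ independent of $j,J,\gamma$. Since $f^{(-j)}=-f^{(j)}\circ T^{-j}$, we may assume $j>0$.

Put $H(\xi)=\sum_{0\le i<j}\|T^i\xi\|^{-2}$. Unique ergodicity, applied to truncations of the non-integrable function $\|\cdot\|^{-2}$, shows that $H/j\to\infty$ uniformly. Since $c\|\xi\|^{-2}-C\le f''(\xi)\le C\|\xi\|^{-2}$, we get $F''\asymp H$ for large $j$. In particular $F$ is convex on $J$, and the set on the left of (6) has at most two components.

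Take one component, with length $w>0$ and midpoint $\xi_0$. Put $r=H(\xi_0)^{-1/2}$, so that $r\le\|T^i\xi_0\|$ for $0\le i<j$. The interval $I\cap[\xi_0-r/2,\xi_0+r/2]$ therefore lies in $J$, and $F''\asymp r^{-2}$ on it.

The second difference of $F$ at $\xi_0$ with step $\min(w,r)/2$ is at most $4\varepsilon$. For small $\varepsilon$ this forces $w\le C\sqrt\varepsilon\,r$. Convexity also gives $|F'(\xi_0)|\le4\varepsilon/w$. So, for a small constant $c>0$ and all $\xi\in I$ with $|\xi-\xi_0|\le cw/\sqrt\varepsilon$, Taylor's formula gives
$$|F(\xi)-\gamma|\le\varepsilon+4c\sqrt\varepsilon+C'c^2\le1.$$
This proves (6).

By minimality, all the intervals $J$ have length at most $\varepsilon$ once $|j|\ge j_0(\varepsilon)$. Cut $[-U,U]$ into a fixed number of intervals of length at most $\zeta$. Consider the points of $K'$ whose first two coordinates are within $\varepsilon$ of $J$ and $T^jJ$, and whose third coordinate lies in a given one of these intervals. By (5), their third coordinates differ by at most $\omega(3\varepsilon)$.

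Put $\varepsilon'=\varepsilon+\omega(3\varepsilon)$. The contribution of $(j,J)$ to $E(\Theta,\varepsilon)$ is thus covered by boundedly many sets $\{\xi\in J:|F-\gamma|\le\varepsilon'\}$ with $|\gamma-\Theta|\le U$. By (6), all $|j|\ge j_0$ together contribute at most
$$C\sqrt{\varepsilon'}\sum_j\operatorname{Leb}\{|f^{(j)}-\Theta|\le U+1\}\le C\sqrt{\varepsilon'}\Big(\frac{2U+2}{\inf f}+1\Big).$$
The contribution of the finitely many remaining $j$ tends to $0$ as $|\Theta|\to\infty$. ∎

### Good points

Let $P\to\infty$, and let $q=q(P)$ be an integer tending to infinity slowly. For $\sqrt P<n\le P$ put
$$p=\lceil\log_2P\rceil+q,\qquad N=2^n,\qquad \ell=2^{n-p}.$$
The *windows* are the intervals $[i\ell,(i+1)\ell)\subset[0,qN)$.

By a diagonal argument, we choose $q$ so slowly that $q\le\log\log P$, that $4^q\omega(1/P)\to0$, and that the conclusion of Lemma 4 still holds for $\chi=1_K-\rho(K)$. Then
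$$n\ell/N\le2^{-q},\qquad \ell\le N/P,\qquad \ell/P^2\to\infty.\tag{7}$$

Let $G_n$ be empty unless $M_n$ and $M_{n-p}$ both lie in $\mathcal K$. If they do, let $G_n$ be the set of $z=(x,s,y,u)$ such that:

* **(G1)** In every window, $z_t\in K$ for at least $3/4$ of the time.
* **(G2)** $\|T^kx\|,\|T^ky\|\ge\theta N/(N+|k|)^2$ for all $k\in\mathbb Z$.
* **(G3)** $x,y\in I_0$.

Here $I_0$ is a fixed set on which $f,g$ are bounded and the Birkhoff averages of $f,g,h$ converge uniformly in both time directions. By Egorov's theorem we choose it so that (G3) has probability greater than $0.99$.

The set of $x$ violating (G2) has Lebesgue measure $O(\theta)$, uniformly in $N$. The laws of $x$ and $y$ are absolutely continuous. So we can fix $\theta>0$ such that (G2) has probability greater than $0.99$. Admissibility and Lemma 4 then give
$$\operatorname{Av}\rho(G_n^c)\le0.04+o(1).\tag{8}$$

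In Case II, let $L_n$ be the set of $z\in G_n$ for which there is an integer $m$, called a *link*, with
$$|f^{(m)}(x)|\le3\ell,\qquad |y-T^mx|<\frac{c_0}{2N}.\tag{9}$$
In Case I, put $L_n=\emptyset$.

## 6. Matching the jumps

An *$n$-pair* consists of two points $z=(x,s,y,u)$ and $z'=(x+a,s',y+b,u')$ of $G_n$ with
$$|s-s'|,|u-u'|\le1/P,\qquad \sigma:=N\max(|a|,|b|)\in[4^{-q},2^{-q}].$$

**Proposition 6.** For all large $P$ and all $\sqrt P<n\le P$, every $n$-pair satisfies $z\in L_n$ and $|b|\le2|a|$. In particular, there are no $n$-pairs in Case I.

*Proof.* Take any sequence of $n$-pairs with $P\to\infty$. It suffices to prove the conclusion along a subsequence. We may assume that
$$(M_n,x,y)\to(Y,x_*,y_*)\ \text{ with }Y\in\mathcal K,\qquad (Na/\sigma,Nb/\sigma)\to(\alpha,\alpha')\ne(0,0).$$
By (G2) and (4), the vertical lines of $x_*$ and $y_*$ avoid $\Sigma$.

**Step 1: the drift changes little on a window.** Fix $R>0$ and consider times $0\le t\le RN$. Write $z_t=(T^{k(t)}x,s_t,T^{l(t)}y,u_t)$. The indices involved are $O_R(N)$. By (G2), the corresponding iterates stay at distance at least $\theta_R/N$ from $B$, for some $\theta_R>0$. Since $a,b=o(1/N)$, non-splitting applies. Put
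$$A_f(t)=f^{(k(t))}(x+a)-f^{(k(t))}(x)+s-s',$$
$$A_g(t)=g^{(l(t))}(y+b)-g^{(l(t))}(y)+u-u',\qquad D=\iota A_f-A_g.$$

Let $J$ be the block of indices traversed in a time interval of length at most $2\ell$. By (1), (3) at scale $n-p$, and (7), for every $V>0$,
$$\sum_{k\in J,\ \|T^kx\|\ge V/N}|f(T^kx+a)-f(T^kx)|\le C\sigma\,(V^{-1}+2^{-q}).\tag{10}$$
The same holds for $g,y,b$. Taking $V=\theta_R$ shows that $A_f$ and $A_g$ vary by $o(1)$ on any two consecutive windows. There are $R2^p=o(\ell)$ windows, so $A_f=o(\ell)$ throughout.

**Step 2: the two drifts agree.** Suppose $z_t\in K$. Since $s_t$ and $u_t$ are away from the floor and roof, the first component of $z'_{t+A_f(t)}$ is $(T^{k(t)}x+a,s_t)$. If also $|D(t)|\le\zeta$, then
$$z'_{t+A_f(t)}=\big(T^{k(t)}x+a,\ s_t,\ T^{l(t)}y+b,\ u_t+D(t)\big).\tag{11}$$

The first component determines $k(t)$ and $s_t$, hence $t$. So the piecewise translation $t\mapsto t+A_f(t)$ is injective and measure-preserving on $\{t:z_t\in K\}$. It moves points by $o(\ell)$. By (G1) for $z$ and $z'$, the $i$-th window therefore contains a time $t_i$ with
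$$z_{t_i}\in K\quad\text{and}\quad z'_{t_i+A_f(t_i)}\in K.$$

By (11) and (5), $|D(t_i)|\le\zeta$ implies $|D(t_i)|\le\omega(1/P)$. By Step 1, $D(t_0)=o(1)$ and $D(t_{i+1})-D(t_i)=o(1)$, uniformly in $i$. Induction gives
$$|D(t_i)|\le\omega(1/P)=o(\sigma)\quad\text{for all }i.$$

Let $J_i=[k(t_i),k(t_{i+1}))$. Let $J'_i$ be the block between $l(t_i)$ and $l(t_{i+1})$, including the smaller endpoint and excluding the larger. Subtracting consecutive values of $D$, we obtain
$$\sum_{k\in J_i}\big(f(T^kx+a)-f(T^kx)\big)=\sum_{l\in J_i'}\big(g(T^ly+b)-g(T^ly)\big)+o(\sigma).\tag{12}$$

**Step 3: the crossings agree.** Put $\kappa=\iota\int f/\int g$. Suppose $\alpha\ne0$, and let $(\tau,v)$ be a crossing of $x_*$ with $\tau>0$. Take $R>\tau\int f$.

By (4) and convergence of crossings, there is an index $k$ with $T^kx=\beta+(v+o(1))/N$ and $k/N\to\tau$. Choose $i$ with $k\in J_i$. By (G3), all indices in $J_i$ are $(\tau+o(1))N$, and all indices in $J_i'$ are $(\kappa\tau+o(1))N$. The same asymptotics hold for the corresponding Birkhoff sums of $h$.

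The point $x_*$ has only one crossing at time $\tau$. So for each fixed $V>|v|$, eventually $k$ is the only index in $J_i$ whose iterate is within $V/N$ of $B$. Apply (1) to this term and (10) to the others, and then let $V\to\infty$. The left side of (12), divided by $\sigma$, tends to $-C^\pm_\beta(f)\alpha/v\ne0$.

Apply the same reasoning to the right side. It would be $o(\sigma)$ along a subsequence, unless $y_*$ has a crossing $(\kappa\tau,v')$ whose index $l$ eventually lies in $J'_i$. So this is the case, and
$$C_\beta^{\pm}(f)\,\frac{\alpha}{v}=C_{\beta'}^{\pm}(g)\,\frac{\alpha'}{v'},\tag{13}$$
where the signs are those of $v$ and $v'$ respectively. In particular $\alpha'\ne0$.

The symmetric argument applies when $\alpha'\neq0$. Hence both $\alpha$ and $\alpha'$ are nonzero, and the crossings correspond in both directions. By (13), $v'/v$ takes finitely many values. Lemma 3 gives $|\kappa|=1$, which excludes Case I. In Case II it gives $x_*=y_*$.

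**Step 4: the link.** We are now in Case II. Fix one crossing with $\tau>0$, and take $k,l,i$ as in Step 3. The two approximating crossings lie on the same horizontal separatrix, so $\beta=\beta'$ and $v=v'$. By (13), $\alpha=\alpha'$, and hence eventually $|b|\le2|a|$.

Moreover $\delta:=T^ly-T^kx=o(1/N)$. Backward non-splitting gives $y=T^mx+\delta$ with $m=k-l$.

Both $f^{(k+1)}(x)-s$ and $f^{(l+1)}(y)-u$ lie in $(t_i,t_{i+1}]$, so they differ by at most $2\ell$. By (1), (3) and (G2),
$$f^{(l+1)}(y)=f^{(l+1)}(T^mx)+O(|\delta|nN)=f^{(k+1)}(x)-f^{(m)}(x)+o(n).$$
Thus $|f^{(m)}(x)|\le2\ell+O(n)\le3\ell$, and $z\in L_n$. ∎

## 7. Proof of Theorem B

We first show that there are many pairs, by averaging entropy over scales (cf. [HS]).

**Lemma 7.** $\operatorname{Av}\rho(L_n)\ge0.92-o(1)$.

*Proof.* Let $\mathcal Q_j$ be the partition according to dyadic squares of side $2^{-j}$ in $(x,y)$. By (G3), the heights $(s,u)$ of points of the sets $G_n$ lie in a fixed square. Let $\mathcal V$ be the partition of this square into cells of side $1/P$, together with its complement.

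Let $H_j$ be the base 2 entropy of $\mathcal Q_j\vee\mathcal V$ under $\rho$. By (1), an interval of length $2^{-j}$ has probability $O(j2^{-j})$ under the law of $x$. Hence
$$j-O(\log j)\le H_j\le2j+O(\log P).$$
Telescoping gives
$$\operatorname{Av}(H_{n+2q}-H_{n+q})\ge q(1-o(1)).\tag{14}$$

Fix an atom of $\mathcal Q_{n+q}\vee\mathcal V$. The partition $\mathcal Q_{n+2q}$ divides it into a $2^q\times2^q$ array of small squares. Two points of $G_n$ in this atom either form an $n$-pair or satisfy $\max(|a|,|b|)<2^{-n-2q}$. By Proposition 6:

* $G_n\setminus L_n$ meets at most $4$ small squares;
* $L_n$ meets at most $3$ small squares in each column, since $|b|\le2|a|$ for $n$-pairs.

The set $G_n^c$ meets at most $4^q$ small squares. Conditioning on which of these three sets contains $z$ costs at most $\log_23$. Therefore
$$H_{n+2q}-H_{n+q}\le q\,\rho(L_n)+2q\,\rho(G_n^c)+O(1).$$
Average, divide by $q\to\infty$, and use (8) and (14). ∎

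In Case I the sets $L_n$ are empty, so Lemma 7 is a contradiction. **This proves Theorem B(2).**

Now consider Case II. Suppose that with positive probability $y$ lies in the $T$-orbit of $x$. By ergodicity this holds almost surely, so $(y,u)=T^f_t(x,s)$ for a unique $t$. This $t$ is an invariant function, hence constant, and $\rho$ is off-diagonal. We therefore assume that almost surely $y$ is not in the orbit of $x$, and derive a contradiction.

**Links persist.** Put $w=\lfloor\frac12\log_2P\rfloor$. Suppose $z\in L_n\cap L_{n+w}$, with links $m$ and $m'$. By (9),
$$|m|,|m'|=O(N/\sqrt P),\qquad |T^mx-T^{m'}x|<c_0/N.$$
For large $P$, (2) gives $m=m'$.

By Lemma 7, for each large $P$ there is an $n$ with
$$\rho(L_n\cap L_{n+w}\cap L_{n+2w}\cap L_{n+3w})\ge\tfrac12.$$
A point of this intersection has the same link $m$ at all four scales. Consequently
$$y=T^mx+\delta,\qquad|\delta|=O(N^{-1}P^{-3/2}),\qquad|f^{(m)}(x)|\le3\ell.\tag{15}$$
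For each fixed $m$, our assumption gives $\rho\{|y-T^mx|\le2^{-\sqrt P}\}\to0$. So we can choose $z=z(P)$ in the intersection with $|m|\to\infty$. Put
$$\Theta=u-s+f^{(m)}(x).$$
Then $|\Theta|\to\infty$ and $\Theta=O(\ell)$.

**The second coordinate shadows the time-$\Theta$ shift of the first.** Let $t\in[0,N]$, and write $k=k(t)$, $l=l(t)$ and $j=l+m-k$. Non-splitting, (3), (G2) and (15) give
$$T^ly=T^j(T^kx)+\delta,\qquad f^{(l)}(y)-f^{(l)}(T^mx)=O(|\delta|nN)=o(1).$$
By the cocycle identity,
$$u_t-s_t=\Theta-f^{(j)}(T^kx)+o(1).$$
Whenever $z_t\in K$, it follows that $j=O(\ell)$ and that, for $\xi=T^kx$,
$$\operatorname{dist}\big((\xi,T^j\xi,\Theta-f^{(j)}(\xi)),K'\big)=o(1).\tag{16}$$
These estimates are uniform in $t$.

By (G1), the times $t\in[0,N]$ with $z_t\in K$ have measure at least $3N/4$. Each index $k$ accounts for a measure at most $U$ of them. So (16) holds for at least $3N/(4U)$ indices $k=O(N)$, each with some $j=O(\ell)$.

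**Thickening.** By Lemma 2, only $O(\sqrt P)$ indices $i=O(N)$ satisfy $\|T^ix\|<\sqrt P/N$. Discard each $k$ that lies within $|j|+1$ of such an index. This removes $O(\sqrt P\,\ell)=o(N)$ indices.

Take a remaining $k$ and any $\xi\in I$ with $|\xi-T^kx|\le1/N$. Non-splitting applies up to the $j$-th iterate. By (3) at scale $n-p$ and (7),
$$|f^{(j)}(\xi)-f^{(j)}(T^kx)|\le\frac CN\Big(\frac N{\sqrt P}+n\ell\Big)=o(1).$$
So (16) holds for all these $\xi$.

We have found at least $N/(2U)$ intervals of length at least $1/N$ on which (16) holds. By Lemma 2 they have bounded overlap. Hence there are $c>0$ and $\varepsilon_P\to0$ with
$$\operatorname{Leb}E(\Theta,\varepsilon_P)\ge c.$$
Since $|\Theta|\to\infty$, this contradicts Lemma 5. **This proves Theorem B(1).** ∎

## 8. Proofs of Theorem A and Corollary C

**Theorem A.** The special flow representation is standard (see [Rav]). We check that it can be chosen to fit Theorem B.

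For almost every class, the period map is injective on $H_1(S,Z;\mathbb Z)$. Then every saddle connection is a null-homologous loop. In a minimal component, take a transversal arc and a dense outgoing separatrix. Let $I$ be the subarc between their first two intersections, parametrized by the 1-form.

The backward orbits of the endpoints of $I$ do not meet its interior. So the return map is an irreducible interval exchange whose partition points are exactly the last intersections of incoming separatrices with $I$. The return time $f$ is smooth elsewhere, up to the endpoints of $I$.

Near a saddle, take coordinates in which the Hamiltonian is a multiple of $xy$. The passage time at level $e>0$ has the form
$$t(e)=\int_e^1V(x,e/x)\,\frac{dx}x,$$
with $V$ smooth and positive. Differentiating,
$$e\,t'(e)=-V(e,1)+\int_e^1V_y(e/y,y)\,dy\to-V(0,0),\qquad e\,(e\,t'(e))'=O(e|\log e|).$$
Thus $e^2t''(e)\to V(0,0)>0$. On each side of each partition point, $f$ is a smooth function plus a nonempty finite sum of such terms. Hence $f\in\mathrm{Log}(T)$, after normalizing $I$ to have length one.

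It remains to compare null sets. Push the $i$-th exchanged interval slightly forward along the flow, and join its endpoints to saddles along the separatrices used above. This gives a class $\gamma_i\in H_1(S,Z;\mathbb Z)$ whose period is the length of that interval. A first return orbit from the $j$-th interval, closed up along $I$, is a cycle in $S\setminus Z$ whose intersection number with $\gamma_i$ is $\pm\delta_{ij}$. So the $\gamma_i$ are linearly independent.

The length vector is therefore the image of the cohomology class under a surjective linear map with integer matrix. There are countably many such maps and countably many permutations. So, outside a null set of classes, $T$ is admissible.

Part 1 now follows from Theorem B(1). For part 2, note that $(T^f_{\kappa t})$ is isomorphic to the special flow under $f/|\kappa|$, reversed if $\kappa<0$. Apply Theorem B(2). ∎

**Corollary C.** The product measure gives zero mass to pairs on the same orbit. By MSJ, almost all of its ergodic components equal the product, so the flow is weakly mixing.

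The graph of a commuting automorphism carries an ergodic self-joining, so the centralizer is $\{\varphi_t\}\cong\mathbb R$. By a theorem of Ryzhikov [Ry], a weakly mixing flow with two-fold MSJ has MSJ of all orders. The nontrivial factors of such a flow are the fixed algebras of compact subgroups of its centralizer [dJR]. So the flow is prime.

Finally, $t\mapsto\varphi_t$ is a continuous bijective homomorphism from $\mathbb R$ onto the centralizer, which is a Polish group. It is therefore a homeomorphism, and the flow is not rigid. Being prime, it has no nontrivial rigid factor, which means that it is mildly mixing. ∎

## References

* [BU] P. Berk, C. Ulcigrai, *Disjointness of rescalings of smooth area preserving flows on surfaces*, arXiv:2606.10714.
* [dJR] A. del Junco, D. Rudolph, *On ergodic actions whose self-joinings are graphs*, Ergodic Theory Dynam. Systems 7 (1987).
* [FK] B. Fayad, A. Kanigowski, *Multiple mixing for a class of conservative surface flows*, Invent. Math. 203 (2016).
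* [FKU] K. Frączek, A. Kanigowski, C. Ulcigrai, *Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus*, arXiv:2505.13193.
* [FL1] K. Frączek, M. Lemańczyk, *On mild mixing of special flows over irrational rotations under piecewise smooth functions*, Ergodic Theory Dynam. Systems 26 (2006).
* [FL2] K. Frączek, M. Lemańczyk, *Smooth singular flows in dimension 2 with the minimal self-joining property*, Monatsh. Math. 156 (2009).
* [HS] M. Hochman, P. Shmerkin, *Local entropy averages and projections of fractal measures*, Ann. of Math. 175 (2012).
* [JKRW] R. Jones, R. Kaufman, J. Rosenblatt, M. Wierdl, *Oscillation in ergodic theory*, Ergodic Theory Dynam. Systems 18 (1998).
* [K] A. Kanigowski, *Ratner's property for special flows over irrational rotations under functions of bounded variation*, arXiv, February 2013.
* [KK] A. Kanigowski, J. Kułaga-Przymus, *Ratner's property and mild mixing for smooth flows on surfaces*, arXiv:1409.2987.
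* [KKU] A. Kanigowski, J. Kułaga-Przymus, C. Ulcigrai, *Multiple mixing and parabolic divergence in smooth area-preserving flows on higher genus surfaces*, arXiv:1606.09189.
* [KLU] A. Kanigowski, M. Lemańczyk, C. Ulcigrai, *On disjointness properties of some parabolic flows*, arXiv:1810.11576.
* [M] H. Masur, *Interval exchange transformations and measured foliations*, Ann. of Math. 115 (1982).
* [MS] H. Masur, J. Smillie, *Hausdorff dimension of sets of nonergodic measured foliations*, Ann. of Math. 134 (1991).
* [R] M. Ratner, *Horocycle flows, joinings and rigidity of products*, Ann. of Math. 118 (1983).
* [Rav] D. Ravotti, *Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces*, arXiv:1610.08743.
* [Ry] V. Ryzhikov, *Around simple dynamical systems. Induced joinings and multiple mixing*, J. Dynam. Control Systems 3 (1997).
* [U1] C. Ulcigrai, *Weak mixing for logarithmic flows over interval exchange transformations*, J. Mod. Dyn. 3 (2009).
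* [U2] C. Ulcigrai, *Absence of mixing in area-preserving flows on surfaces*, Ann. of Math. 173 (2011).
* [V] W. Veech, *Gauss measures for transformations on the space of interval exchange maps*, Ann. of Math. 115 (1982).
* [Z] Y. Zhai, *Special flow systems with the minimal self-joining property*, arXiv:2507.10962.
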